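\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CI}{\mathcal C^\infty}
\newcommand{\maE}{\mathcal E}
\newcommand{\maG}{\mathcal G}
\newcommand{\maH}{\mathcal H}
\newcommand{\maK}{\mathcal K}
\newcommand{\maM}{\mathcal M}
\newcommand{\maO}{\mathcal O}
\newcommand{\maQ}{\mathcal Q}
\newcommand{\maR}{\mathcal R}
\newcommand{\maS}{\mathcal S}
\newcommand{\maV}{\mathcal V}
\newcommand{\bj}{\mathbf j}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\XGV}{X_{\mathrm{GV}}}

\begin{document}

\title[Asymptotics of bound states]{Complete asymptotics at infinity for the bound states of atoms and molecules: Cascades and the Georgescu--Vasy space}
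\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrete eigenfunctions of atoms, and of molecules with fixed nuclei, have complete asymptotic expansions at infinity in almost every direction of $\RR^{3N}$. The number $N$ of electrons is arbitrary, and they may be fermions or bosons. The leading term is the product of Agmon's exponential, explicit powers, an explicit correlation factor, and finite matrices that link the ground states of the successive ions. It is nonzero for bosonic ground states, and for the fermionic ground states of atoms with at most ten electrons and large nuclear charge. If the ionization energies increase strictly, we also prove an explicit bound on all of $\RR^{3N}$, which is two-sided for bosonic ground states. The expansions are carried from one face of the Georgescu--Vasy space to the next by an Agmon estimate with polynomial loss.
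\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We obtain complete asymptotic expansions for the bound states of Coulomb Hamiltonians when several, or all, of the electrons go to infinity. Our starting point is the paper \cite{AMN} of Ammann, Mougel, and Nistor, where the Georgescu--Vasy compactification $\XGV$ is used to prove regularity estimates that are uniform at infinity. A discrete eigenfunction vanishes to infinite order at the boundary of $\XGV$, so its structure there appears only after the exponential decay has been divided out. We expand the quotient in terms of the boundary defining functions and compute the leading term.

\subsection{Basic notation and constructions}
Fix nuclei with positions $R_a\in\RR^3$ and charges $Z_a>0$. Put $Z=\sum_a Z_a$, $v(x)=-\sum_a Z_a|x-R_a|^{-1}$, and
\[
 H_n=\sum_{i=1}^n\bigl(-\tfrac12\Delta_i+v(x_i)\bigr)+\sum_{i<j}\frac1{|x_i-x_j|}\,.
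\]
This operator acts on $\maH_n$, the antisymmetric or the symmetric $n$th tensor power of $L^2(\RR^3;\CC^{\mathsf s})$. The statistics and the number $\mathsf s$ of spin states are fixed, $\maH_0=\CC$, and $H_0=0$. Let $\psi$ be an eigenfunction of $H_N$ with eigenvalue $E_N$, \emph{not necessarily the lowest one}. For $n<N$ let $E_n=\inf\operatorname{spec}H_n$. We assume throughout that
\begin{equation}\label{eq.binding}
 E_N<E_{N-1}<\dots<E_1<E_0=0\,.
\end{equation}
By the HVZ theorem and Zhislin's theorem \cite{CFKS,Zh}, this holds for every discrete eigenvalue if $N<Z+2$. So it holds for positive ions, neutral systems, and singly charged negative ions. We write $h_n=H_n-E_n$. The successive \emph{ionization energies} are $I_j=E_{N-j}-E_{N-j+1}$.

For $x\in\RR^{3n}$, let $r_1\ge\dots\ge r_n$ be the numbers $|x_i|$ in decreasing order, and put
\begin{equation}\label{eq.rho}
 \rho_n(x)=\max_{\xi\in K_n}\sum_j \xi_jr_j\,,\qquad
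 K_n=\Bigl\{\xi\in[0,\infty)^n \Bigm| \tfrac12\sum_{i\le j}\xi_i^2\le E_{n-j}-E_n\ \text{for all }j\Bigr\}.
\end{equation}
This is the Agmon distance from $x$ to the origin, but only formula \eqref{eq.rho} will be used.

A \emph{cascade} is a sequence of integers $\bj=(0=j_0<j_1<\dots<j_m\le N)$. It is \emph{complete} if $j_m=N$. It describes a process in which the blocks of electrons $B_\mu=\{j_{\mu-1}+1,\dots,j_\mu\}$ leave the molecule one after another. We put
\begin{gather*}
 n_\mu=N-j_\mu\,,\qquad d_\mu=3|B_\mu|\,,\qquad \kappa_\mu=\sqrt{2(E_{n_\mu}-E_{n_{\mu-1}})}\,,\qquad y_\mu=(x_i)_{i\in B_\mu}\,,\\
 t_\mu=|y_\mu|/\kappa_\mu\,,\qquad \omega_\mu=y_\mu/t_\mu=(p_i)_{i\in B_\mu}\,,\qquad q_\mu=t_{\mu+1}/t_\mu\quad(\mu<m)\,.
\end{gather*}
One may think of $t_\mu$ as the time since the block $B_\mu$ left, and of $p_i$ as the velocity of the electron $i$. Let $\Omega_\mu$ be the open subset of the sphere $|\omega_\mu|=\kappa_\mu$ on which the numbers $|p_i|$ are positive and strictly decreasing and
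\[
 \tfrac12\sum_{j_{\mu-1}<i\le j}|p_i|^2<E_{N-j}-E_{n_{\mu-1}}\qquad\text{for }j_{\mu-1}<j<j_\mu\,.
\]
For a block of one electron, $\Omega_\mu$ is the whole sphere. Let
\[
 \maM_\bj=\bigl\{(q,\omega)\bigm|\omega_\mu\in\Omega_\mu,\ \ 0\le q_\mu<1,\ \ q_\mu|p_{j_\mu+1}|<|p_{j_\mu}|\bigr\},
\]
and let $\Gamma_\bj\subset\RR^{3j_m}$ be the open cone on which all $t_\mu$ are positive and $(q,\omega)\in\maM_\bj$. Up to permutations of the electrons, the cones of the complete cascades cover the complement of finitely many quadrics in $\RR^{3N}$ (Lemma~\ref{lem.geometry}). The functions $q_1,\dots,q_{m-1},1/t_m$ are local defining functions for the hyperfaces of $\XGV$ that arise from the subspaces $\{x_i=0\text{ for }i>j_\mu\}$; see \cite{AMN1,AMN} for this space.

Finally, we define $t^\beta=\prod_\mu t_\mu^{\beta_\mu(\omega_\mu)}$ and the \emph{correlation factor} $J$ by
\begin{gather}
 \beta_\mu=-\frac{d_\mu-1}2+\sum_{i\in B_\mu}\frac{Z-n_\mu}{|p_i|}-\sum_{i<j\text{ in }B_\mu}\frac1{|p_i-p_j|}\,,\label{eq.beta}\\
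 \log J=-\sum_{\mu<\nu}\ \sum_{i\in B_\mu,\,j\in B_\nu}\int_0^{t_\nu}\Bigl(\frac1{|x_i-x_j-s(p_i-p_j)|}-\frac1{|x_i-sp_i|}\Bigr)\,ds\,.\label{eq.J}
\end{gather}
These integrals are elementary, and $J$ is homogeneous of degree zero.

\subsection{Statement of the main results and comments}
The spin indices of the electrons that have left are suppressed from the notation. The next theorem is the case $j_m=N$ of Theorem~\ref{thm.general}, which also allows some electrons to stay near the nuclei.

\begin{theorem}\label{thm.main}
Let $\bj$ be a complete cascade. There are linear maps $a_\mu(\omega_\mu):\ker h_{n_{\mu-1}}\to\ker h_{n_\mu}$, smooth in $\omega_\mu\in\Omega_\mu$, and polynomials $b_l$ in $\log t_1,\dots,\log t_m$ with coefficients in $\CI(\maM_\bj)$, such that, for every $k\ge1$,
\begin{gather*}
 \psi(x)=e^{-\rho_N(x)}\,t^\beta J(x)\Bigl(a(\omega)+\sum_{l=1}^{k-1}t_m^{-l}\,b_l+O\bigl(t_m^{-k}(\log t_1)^{C}\bigr)\Bigr),\\
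 a(\omega)=a_m(\omega_m)\cdots a_1(\omega_1)\psi\,.
\end{gather*}
For each $\varepsilon>0$ and each compact $\maK\subset\maM_\bj$, this holds uniformly for $(q,\omega)\in\maK$, $t_1\ge2$, and $t_m\ge t_1^\varepsilon$.
\end{theorem}

In particular, $\psi$ has a complete expansion along almost every ray. If $I_1\le\dots\le I_N$, as is observed for atoms in nature, only the cascade $(0,1,\dots,N)$ is needed. Its cone is then the whole set $|x_1|>\dots>|x_N|>0$, and the leading term is a constant multiple of
\begin{equation}\label{eq.sequential}
 J(x)\,a(\omega)\prod_{j=1}^N|x_j|^{\beta_j}e^{-\kappa_j|x_j|}\,,\qquad
 \kappa_j=\sqrt{2I_j}\,,\quad \beta_j=\frac{Z-N+j}{\kappa_j}-1\,.
\end{equation}
Theorem~\ref{thm.main} does not assume this monotonicity.

By the \emph{bosonic ground state} we mean the positive ground state for symmetric statistics and $\mathsf s=1$. For $N=2$ it is the spatial part of the physical ground state.

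\begin{theorem}\label{thm.nonzero}
For the bosonic ground state, $a(\omega)>0$ for all cascades and all $\omega$. For fermions with $\mathsf s=2$, assume one of the following.
\begin{enumerate}[\rm(i)]
\item There is one nucleus, $N\le10$, and $Z$ is large enough.
\item The charges and positions are $Z_a^0/\gamma$ and $\gamma R_a^0$, with $\gamma>0$ small enough, and the lowest $\lceil N/2\rceil$ eigenvalues of $-\frac12\Delta-\sum_aZ_a^0|x-R_a^0|^{-1}$ on $L^2(\RR^3)$ are simple.
\end{enumerate}
Then, for every ground state $\psi$, we have $I_1<\dots<I_N$ and $a\not\equiv0$ for the cascade $(0,1,\dots,N)$. In case {\rm(i)}, $a\ne0$ almost everywhere.
\end{theorem}

Our last result covers all directions, including those in which electrons collide.

\begin{theorem}\label{thm.global}
Assume $I_1<\dots<I_N$. With $\kappa_j$ and $\beta_j$ as in \eqref{eq.sequential} and $\jb x=(1+|x|^2)^{1/2}$, let
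\[
 w_N(x)=\prod_{j\le N}\jb{x_j}^{\beta_j}e^{-\kappa_j|x_j|}\prod_{i<j\le N}\Bigl(\frac{\jb{x_i-x_j}}{\jb{x_i}+\jb{x_j}}\Bigr)^{1/(\kappa_j-\kappa_i)},
\]
and let $\Upsilon_N(x)$ be the maximum of $w_N(\pi x)$ over all permutations $\pi$ of the electrons. Then $|\psi|\le C\,\Upsilon_N$ on $\RR^{3N}$. The bosonic ground state also satisfies $\psi\ge C^{-1}\Upsilon_N$.
\end{theorem}

The exponential rate of decay is classical. Anisotropic upper bounds are due to Deift, Hunziker, Simon, and Vock \cite{DHSV} and to Agmon \cite{Ag}. Carmona and Simon \cite{CS} proved that $-\log\psi/\rho_N\to1$ for positive ground states. Upper bounds in terms of the $I_j$, with polynomial factors, were obtained by Ahlrichs, M.~and T.~Hoffmann-Ostenhof, and Morgan \cite{HHA,AHHM}. For two electrons, lower bounds can be found in \cite{AHHM,HJL}. The two-sided bounds of \cite{HJL} differ by stretched exponential factors, but they remain valid at the ionization threshold, which we exclude.

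Asymptotic formulas were proved for positive ground states in the two-cluster region, where one electron is much farther out than all the others. See Lieb and Simon \cite{LS}, the papers \cite{CHH,Br}, and the recent quantitative result of Goto \cite{Go1}. Three-body bound states were studied by Merkuriev \cite{Me}. The idea that the wave function factorizes through the ground states of the ions appears in the heuristic work of Katriel and Davidson \cite{KD}. For fermions, Goto \cite{Go2} recently proved that the ground state density decays at the rate given by $I_1$ when $N=3$ and $Z$ is large. We know of no earlier proof of an asymptotic formula for $N$-electron bound states in an open set of directions. Already for $N=3$, the matching bounds of Theorem~\ref{thm.global} appear to be new.

Two questions are left open. We give no expansion on the exceptional quadrics, and we do not decide whether $a\not\equiv0$ for a general fermionic state.

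\subsection{Contents of the paper}
Section~\ref{sec.prelim} collects standard facts and the geometry of cascades. Section~\ref{sec.weights} constructs weights that differ from $\rho_n$ only by a logarithm. Formal solutions are built in Section~\ref{sec.formal}. Section~\ref{sec.block} treats the escape of a single block, and Section~\ref{sec.cascade} proves the expansion by induction on the number of blocks. Theorems~\ref{thm.nonzero} and~\ref{thm.global} are proved in Sections~\ref{sec.leading} and~\ref{sec.global}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Notation and standard facts}
The letters $c$ and $C$ denote positive constants, and $f\asymp g$ means $cg\le f\le Cg$. A function is \emph{symmetric} if it is invariant under permutations of the electrons. Let $\kappa_*=\min_j\sqrt{2I_j}$. Everything said about $(N,E_N)$ applies as well to the ions $(n,E_n)$, $n<N$.

If $u\in H^1(B)$, where $B$ is the unit ball around $x$, then
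\begin{equation}\label{eq.local}
 |u(x)|\le C\bigl(\|u\|_{L^2(B)}+\|h_nu\|_{L^\infty(B)}\bigr),
\end{equation}
with $C$ independent of $x$. This follows from Kato's inequality and the subsolution estimate for Kato class potentials \cite{AS,HK}, applied to $|u|+\|h_nu\|_{L^\infty(B)}$. For a bounded real Lipschitz function $\Xi$ we have Agmon's identity \cite{Ag}
\begin{equation}\label{eq.agmon}
 \operatorname{Re}\jb{\Xi^2u,h_nu}=\jb{\Xi u,h_n\Xi u}-\tfrac12\bigl\||\nabla\Xi|u\bigr\|^2 .
\end{equation}

Let $n<N$. By \eqref{eq.binding}, $\ker h_n$ is finite-dimensional and consists of exponentially decaying functions \cite{Ag}. Let $\Pi_n$ be the projection onto it. Then $h_n\ge2c_0\Pi_n^\perp$ for some $c_0>0$, and we put $S_n=h_n^{-1}\Pi_n^\perp$. If $\Theta$ is a symmetric function with $0\le\Theta\le c_0$, then $\Theta\le2\Pi_n\Theta\Pi_n+2\Pi_n^\perp\Theta\Pi_n^\perp$, and hence
\begin{equation}\label{eq.gap}
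 h_n-\Theta\ge-2\|\Pi_n\Theta\Pi_n\|\,.
\end{equation}

\subsection{The Agmon distance and cascades}
Given a cascade, we write $n=n_m$ and $x=(y,z)$, where $y=(y_1,\dots,y_m)$ and $z\in\RR^{3n}$. We put
\[
 \phi(y)=\sum_\mu\kappa_\mu|y_\mu|\,,\qquad T=\nabla\phi\cdot\nabla=\sum_\mu\partial_{t_\mu}\,.
\]
Note that $\frac12|\nabla\phi|^2=E_n-E_N$.

\begin{lemma}\label{lem.geometry}
\begin{enumerate}[\rm(i)]
\item If $y\in\Gamma_\bj$ and $|z_i|\le|x_{j_m}|$ for all $i$, then $\rho_N(y,z)\ge\phi(y)+\rho_n(z)$. If $\bj$ is complete, then $\rho_N=\phi$ on $\Gamma_\bj$.
\item Outside finitely many quadrics, every point of $\RR^{3N}$ has a permutation that lies in the cone of a complete cascade.
\item In \eqref{eq.rho}, the set $K_n$ may be replaced by $K_n^*=K_n\cap[\kappa_*,\infty)^n$. In particular, $\rho_n(x)\ge\kappa_*|x|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\xi\in K_n$, the vector $(|p_1|,\dots,|p_{j_m}|,\xi)$ lies in $K_N$. This gives the inequality in (i). Now let $\bj$ be complete, $\xi\in K_N$, and $t_{m+1}=0$. Then
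\[
 \sum_i\xi_ir_i\le\sum_\mu t_\mu\sum_{i\in B_\mu}\frac{\xi_i^2+|p_i|^2}2
 =\sum_\mu(t_\mu-t_{\mu+1})\sum_{i\le j_\mu}\frac{\xi_i^2+|p_i|^2}2\le\sum_\mu t_\mu\kappa_\mu^2=\phi\,.
\]

Next let $r_1>\dots>r_N>0$. In the variables $\xi_j^2$, \eqref{eq.rho} maximizes a concave function on a polytope. The maximizer has all $\xi_j>0$, since the square root has infinite slope at $0$. The Lagrange conditions read $r_j/\xi_j=\sum_{l\ge j}\lambda_l$, where $\lambda_l\ge0$ vanishes unless the $l$th constraint is an equality. So the indices at which equality holds form a complete cascade, for which $|p_j|=\xi_j$, $\omega_\mu\in\Omega_\mu$, and $t_1\ge\dots\ge t_m$. Each equation $t_\mu=t_{\mu+1}$ defines a quadric, and (ii) follows. For $j\in B_\mu$ we have $\xi_j^2\ge\xi_{j_\mu}^2\ge2I_{j_\mu}$. This gives (iii) on a dense set, and hence everywhere.
\end{proof}

\section{Weight functions and a priori estimates}\label{sec.weights}

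Agmon's method, with the usual conical partition of unity, loses a factor $e^{\varepsilon|x|}$. We localize at a logarithmic distance from the nuclei instead, and absorb the localization error by \eqref{eq.gap}.

\begin{proposition}\label{prop.weight}
Let $n\le N$. For all large $\lambda$ there is a symmetric Lipschitz function $F\ge0$ on $\RR^{3n}$ such that, with $C$ independent of $\lambda$,
\begin{enumerate}[\rm(i)]
\item $\rho_n-C\log(\lambda+|x|)\le F\le\rho_n$;
\item $\kappa_*/2\le|\nabla F|\le C$ almost everywhere on $\{F>0\}$;
\item $h_n\ge\frac12|\nabla F|^2+|x|^{-1}1_{F>0}-\lambda^{-2}-C\delta_{nN}1_{F=0}$ as forms on $\maH_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $L$ be large. Choose $\chi_0^2+\chi_1^2=1$ on $\RR^3$, with $\chi_0=1$ for $|x|\le L/2$, $\chi_0=0$ for $|x|\ge L$, and $\vartheta=\frac12(|\nabla\chi_0|^2+|\nabla\chi_1|^2)\le CL^{-2}$. For $\maS\subset\{1,\dots,n\}$, let $\chi_\maS=\prod_{j\in\maS}\chi_1(x_j)\prod_{j\notin\maS}\chi_0(x_j)$. The IMS formula \cite{CFKS} gives
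\[
 H_n=\sum_\maS\chi_\maS\Bigl(H_n-\sum_j\vartheta(x_j)\Bigr)\chi_\maS\,.
\]
Multiplication by $\chi_\maS$ preserves the statistics of the electrons outside $\maS$. Apply \eqref{eq.gap} to these electrons, and drop the kinetic energy and the repulsion of the others. This bounds the term in parentheses from below by
\[
 E_{n-|\maS|}-Ce^{-cL}-C\sum_{j\in\maS}|x_j|^{-1}.
\]
The exception is $n=N$, $\maS=\emptyset$, where we use the lower bound $-C$.

Let $\nu(x)$ be the number of electrons with $|x_j|>L$. Where $\chi_\maS\ne0$, all of them belong to $\maS$. Each further element of $\maS$ costs at most $2C/L$ and raises $E_{n-|\maS|}$ by at least $\kappa_*^2/2$. Therefore
\begin{equation}\label{eq.ims}
 h_n\ge E_{n-\nu}-E_n-C_1\sum_{j\le\nu}r_j^{-1}-Ce^{-cL}-C\delta_{nN}1_{\nu=0}\,.
\end{equation}
Take $L$ to be a large multiple of $\log\lambda$, so that $Ce^{-cL}\le\lambda^{-2}$. Let $b=2(C_1+1)/\kappa_*^2$. Define a continuous function $g$ by $g=0$ on $[0,L]$ and $g'(r)=1-b/r$ for $r>L$, and put
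\[
 F(x)=\max_{\xi\in K_n^*}\sum_j\xi_j\,g(r_j)\,.
\]
Lemma~\ref{lem.geometry}(iii) gives (i). Also, $F>0$ exactly when $\nu\ge1$. Almost everywhere, $|\nabla F|^2=\sum_{j\le\nu}\xi_j^2(1-b/r_j)^2$ for a maximizing $\xi$. This gives (ii) and
\[
 \tfrac12|\nabla F|^2\le E_{n-\nu}-E_n-(C_1+1)\sum_{j\le\nu}r_j^{-1}.
\]
Together with \eqref{eq.ims}, this proves (iii).
\end{proof}

\begin{corollary}\label{cor.apriori}
Let $u$ be in the domain of $H_n$ and $|h_nu|\le C\jb x^Ce^{-\rho_n}$. Then $|u|\le C'\jb x^{C'}e^{-\rho_n}$ for some $C'$.
\end{corollary}

\begin{proof}
Let $G=\min(F,\lambda)$. Where $F\le\lambda$ we have $|x|\le C\lambda$, and where $F>\lambda$ we have $\nabla G=0$. So (ii) and (iii) give $h_n-\frac12|\nabla G|^2\ge c/\lambda-C1_{F=0}$. By \eqref{eq.agmon} with $\Xi=e^G$,
\[
 c\lambda^{-1}\|e^Gu\|^2\le C\|u\|^2+\|e^Gu\|\,\|e^Gh_nu\|\,.
\]
Since $G\le\min(\rho_n,\lambda)$, the last norm is at most $\lambda^C$. Hence $\|e^Gu\|\le\lambda^C$. For large $x$, take $\lambda=2\rho_n(x)$ and use (i) and \eqref{eq.local}.
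\end{proof}

\begin{definition}
Let $\maG_N=\ker h_N$. For $n<N$, let $\maG_n$ be the smallest subspace of $\maH_n$ that contains $\ker h_n$ and is stable under $S_n$ and under multiplication by symmetric polynomials.
\end{definition}

By Corollary~\ref{cor.apriori}, these spaces are well defined, and every $g\in\maG_n$ satisfies
\begin{equation}\label{eq.apriori}
 |g(x)|\le C\jb x^Ce^{-\rho_n(x)}
\end{equation}
with $C$ depending on $g$.

\section{Formal solutions}\label{sec.formal}

Fix a cascade. We write $\maM,h,\Pi,S$ for $\maM_\bj,h_n,\Pi_n,S_n$; the operators act in $z$. Let $W(y,z)$ be the sum of all terms of the potential that involve $y$. Then
\[
 P:=e^{\phi}h_Ne^{-\phi}=h+T+\sum_\mu\frac{d_\mu-1}{2t_\mu}-\frac12\Delta_y+W.
\]
Taylor's formula in $z$ and $R_a$ gives the multipole expansion $W\sim\sum_{l\ge1}W_l$. Here $W_l$ is homogeneous of degree $-l$ in $y$, it is a symmetric polynomial in $z$, and
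\[
 W_1=-\sum_{i\le j_m}\frac{Z-n}{|x_i|}+\sum_{i<j\le j_m}\frac1{|x_i-x_j|}\,.
\]
Thus $P\sim h+\sum_{l\ge1}P_l$, where
\[
 P_1=T+\sum_\mu\frac{d_\mu-1}{2t_\mu}+W_1\,,\qquad P_2=-\tfrac12\Delta_y+W_2\,,\qquad P_l=W_l\quad(l\ge3)\,.
\]
Let $\maR=\CI(\maM)[\log t_1,\dots,\log t_m]$ and $\maQ^k=t^\beta t_m^{-k}\maR$ for $k\in\ZZ$. The functions $t_m/t_\mu=q_\mu\cdots q_{m-1}$ are smooth on $\maM$. So are the functions $t_\mu/|x_i-x_j|$ for $i\in B_\mu$ and $i<j\le j_m$. It follows that $\partial_y$ maps $\maQ^k$ to $\maQ^{k+1}$, and that $P_l$ maps the algebraic tensor product $\maQ^k\otimes\maG_n$ to $\maQ^{k+l}\otimes\maG_n$.

\begin{lemma}\label{lem.transport}
The function $J$ is smooth and positive on $\maM$. With $A=t^\beta J$, we have $P_1=ATA^{-1}$. The map $P_1:\maQ^k\to\maQ^{k+1}$ is onto.
\end{lemma}

\begin{proof}
Substitute $s=(1-\sigma)t_\nu$ in \eqref{eq.J}, and let $\tau=t_\nu/t_\mu$. The integral becomes
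\[
 \tau\int_0^1\Bigl(\frac1{|(1-\tau+\sigma\tau)p_i-\sigma\tau p_j|}-\frac1{(1-\tau+\sigma\tau)|p_i|}\Bigr)d\sigma\,.
\]
This is smooth on $\maM$, because $\tau<1$ and $\tau|p_j|<|p_i|$. Since $T(t_\mu-t_\nu)=0$, applying $T$ to the integral gives $|x_i-x_j|^{-1}-|x_i|^{-1}$. With \eqref{eq.beta}, this yields $P_1=ATA^{-1}$.

It remains to solve $Tu=f$ with $u\in t_m^{-k}\maR$, given $f\in t_m^{-k-1}\maR$. Consider
\[
 \int_\epsilon^{t_m}f(t_1-t_m+s,\dots,t_{m-1}-t_m+s,s,\omega)\,ds\,.
\]
The path stays in $\Gamma_\bj$, since the $q_\mu$ decrease with $s$, and $T$ maps this integral to $f$. Put $s=\sigma t_m$. For $\mu<m$, the quotient $(t_\mu-t_m+s)/t_\mu$ is smooth and positive on $[0,1]\times\maM$. So the integral is a finite sum of terms
\[
 t_m^{-k}(\log t)^\alpha\int_{\epsilon/t_m}^1\sigma^{-k-1}(\log\sigma)^l\,c(\sigma,q,\omega)\,d\sigma\,,\qquad c\in\CI([0,1]\times\maM)\,.
\]
Taylor's formula in $\sigma$ shows that this is a polynomial in $1/\epsilon$ and $\log\epsilon$, plus $o(1)$ as $\epsilon\to0$. Its constant term lies in $t_m^{-k}\maR$ and is the required $u$.
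\end{proof}

A \emph{formal series} is a sum $U=\sum_{k\ge k_0}U_k$ with $U_k\in\maQ^k\otimes\maG_n$. We write $U^{<k}=\sum_{l<k}U_l$. The formal equation $PU=Y$ means that $hU_k+\sum_{l\ge1}P_lU_{k-l}=Y_k$ for all $k$. As $P_1$ commutes with $\Pi$, it is equivalent to the recursion
\begin{equation}\label{eq.recursion}
 \Pi^\perp U_k=S\Bigl(Y_k-\sum_{l\ge1}P_lU_{k-l}\Bigr),\qquad
 P_1\Pi U_k=\Pi\Bigl(Y_{k+1}-\sum_{l\ge2}P_lU_{k+1-l}\Bigr).
\end{equation}
The right-hand sides involve only earlier terms of $U$. Lemma~\ref{lem.transport} therefore gives the following.

\begin{corollary}\label{cor.formal}
For every formal series $Y$, the equation $PU=Y$ has a formal solution. At step $k$ of the recursion, one may add any element of $\maQ^k\otimes\ker h$ annihilated by $P_1$. If $m=1$, the first term of a nonzero solution of $PU=0$ is $U_0=t^\beta c(\omega)$, where $c\in\CI(\Omega_1;\ker h)$, and every $c$ determines exactly one solution.
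\end{corollary}

Let $PU=0$ and $k_0=0$. Let $(q,\omega)$ stay in a compact set and $t_m\ge2$. By \eqref{eq.apriori} and Taylor's formula for $W$,
\begin{equation}\label{eq.quasimode}
 |U_k|+1_{\jb z\le ct_m}|PU^{<k}|\le C\,t^\beta t_m^{-k}(\log t_1)^C\jb z^Ce^{-\rho_n(z)},
\end{equation}
where $C$ depends on $k$.

\section{The escape of one block}\label{sec.block}

In this section we consider a system of $n'\le N$ electrons at energy $E_{n'}$ and a cascade with one block, which leaves $n$ electrons behind. We drop the index $\mu$. Thus $y=t\omega\in\RR^d$, $T=\partial_t$, and $P=e^\phi h_{n'}e^{-\phi}$. All estimates are for large $t$ and locally uniform in $\omega\in\Omega$.

\begin{proposition}\label{prop.block}
For each $g\in\maG_{n'}$ there is a unique formal series $\hat g$ such that, for all $k$,
\[
 \bigl\|(e^\phi g-\hat g^{<k})(t\omega,\cdot)\bigr\|_{L^2(|z|\le\sqrt t)}\le Ct^{\beta-k+1/2}.
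\]
If $h_{n'}g\in\maG_{n'}$, then $P\hat g=\widehat{h_{n'}g}$.
\end{proposition}

By uniqueness, $g\mapsto\hat g$ is linear and, for $n'<N$, commutes with multiplication by symmetric polynomials. For $g\in\ker h_{n'}$, Corollary~\ref{cor.formal} shows that $\hat g$ starts with a term $t^\beta c(\omega)$. \emph{We define $a_\mu(\omega)g=c(\omega)$}, taking $n'=n_{\mu-1}$ and $n=n_\mu$.

\subsection{A radiation lemma}
Consider functions $u(t,\omega)$ with values in $\maH_n$, and the norms $\|\jb z^j\partial_t^i\partial_\omega^\alpha u\|_{\maH_n}$. We call $u$ \emph{tame} if each of these norms is bounded by a power of $t$ whose exponent depends only on $\alpha$. We write $u=\maO(t^\sigma)$ if all of them are $O(t^{\sigma+\epsilon})$ for every $\epsilon>0$.

For a tame $u$, it is enough to check the latter bound for $i=j=0$, and only in $L^2$ mean over unit intervals in $t$ and over neighborhoods in $\omega$. The general case follows by interpolation with large $i$ and $j$, and Sobolev's embedding. We use this without further mention.

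Let $\zeta$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Let $\tilde P$ be obtained from $P$ by replacing $W$ with
\[
 \tilde W=W_1+\zeta\bigl(|z|/(2\sqrt t)\bigr)(W-W_1)\,.
\]
Then $\partial_\omega^\alpha\tilde W=O(1/t)$ uniformly in $z$. Moreover, $\tilde W-\sum_{l<k}W_l$ maps $\maO(t^\sigma)$ to $\maO(t^{\sigma-k})$.

\begin{lemma}\label{lem.radiation}
Let $k\ge1$, let $u$ be tame, and assume $\tilde Pu=t^\beta\maO(t^{-k-1})$. Then $u=t^\beta\bigl(c(\omega)+\maO(t^{-1})\bigr)$ with $c\in\CI(\Omega;\ker h)$. If $c=0$, then $u=t^\beta\maO(t^{-k})$.
\end{lemma}

\begin{proof}
\emph{Step 1: near any $\omega_0$, we have $u=\maO(t^\sigma)$ for some $\sigma$.}
Choose $\chi\in\CI_c(\Omega)$ equal to $1$ near $\omega_0$. Choose a smooth $\vartheta\ge0$ on the sphere that vanishes near $\omega_0$ and is at least $1$ where $\chi\ne1$. As for any smooth nonnegative function on the sphere, $|\nabla\vartheta|^2\le C\vartheta$. For $f=\phi-\eta t\vartheta-s\log t$ we get
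\[
 |\nabla f|^2\le\kappa^2-2\eta\vartheta-2s/t+C\eta^2\vartheta+Cs^2/t^2\le\kappa^2-s/t\,,
\]
if $\eta>0$ is small and $t\ge t_0(s)$. On the other hand, $e^{-\phi}\tilde Pe^{\phi}\ge\kappa^2/2-C/t$ on functions supported where $t\ge t_0$ and $\omega\in\operatorname{supp}\chi$. Apply \eqref{eq.agmon} to this operator with $\Xi=e^{\min(f,\Lambda)}$, and let $\Lambda\to\infty$. For large $s$, and every tame $w$ with such support, we obtain
\begin{equation}\label{eq.lossless}
 \|t^{-s-1/2}e^{-\eta t\vartheta}w\|\le\|t^{-s+1/2}e^{-\eta t\vartheta}\tilde Pw\|\,.
\end{equation}

Let $w$ be $\chi u$, cut off to $t\ge t_0$. Let $\mathsf R^\alpha$ denote products of infinitesimal rotations of $y$. They commute with $\tilde P-\tilde W$, so $[\tilde P,\mathsf R^\alpha]w$ is a sum of terms $O(1/t)\,\mathsf R^{\alpha'}w$ with $|\alpha'|<|\alpha|$. For one large $s$ and all $\alpha$, the function $t^{-s+1/2}e^{-\eta t\vartheta}\mathsf R^\alpha\tilde Pw$ is in $L^2$, because $\vartheta\ge1$ where $\nabla\chi\ne0$. By induction on $|\alpha|$, the left side of \eqref{eq.lossless} is finite for every $\mathsf R^\alpha w$, with the same $s$. This proves the claim.

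\emph{Step 2: improving $\sigma$.} Now put $w=t^{-\beta}u$. In polar coordinates,
\[
 t^{-\beta}\tilde Pt^\beta=h+\partial_t-\frac1{2\kappa^2}\partial_t^2+\frac{b(\omega)}t\,\partial_t+R\,,
\]
where $b$ is smooth and $R$ maps $\maO(t^\sigma)$ to $\maO(t^{\sigma-2})$. Suppose that $w=\maO(t^\sigma)$, where $\sigma\ge1-k$ is an integer.

On the range of $\Pi^\perp$, the operator $h+\partial_t-\partial_t^2/(2\kappa^2)$ has the characteristic roots $\kappa^2\pm(\kappa^4+2\kappa^2h)^{1/2}$. They have opposite signs and are bounded away from $0$. On polynomially bounded functions, this operator is therefore inverted by convolution with a kernel of norm at most $Ce^{-c|t|}$. Hence $\Pi^\perp w=\maO(t^{\sigma-1})$.

The function $\xi=\partial_t\Pi w$ satisfies $(1+b/t)\xi-\partial_t\xi/(2\kappa^2)=f_0$, with $f_0=\maO(t^{\sigma-2})$. Since $\xi$ is polynomially bounded,
\begin{equation}\label{eq.ode}
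 \xi(t)=2\kappa^2\int_t^\infty e^{-2\kappa^2(s-t)}(s/t)^{-2\kappa^2b}f_0(s)\,ds=\maO(t^{\sigma-2})\,.
\end{equation}
If $\sigma\ge1$, integration gives $w=\maO(t^{\sigma-1})$. So we may take $\sigma=0$. Then $\xi$ is integrable and $w=c(\omega)+\maO(t^{-1})$. If $c=0$, we integrate from infinity and continue until $w=\maO(t^{-k})$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop.block}}
Uniqueness is clear. Put $u_g=\zeta(|z|/\sqrt t)\,e^\phi g$. On any region $|z|\le C\sqrt t$, the $y$-derivatives of the potential are bounded. Difference quotients in $y$ and Caccioppoli's inequality then give, for concentric balls $B'\Subset B$ of fixed radii in this region,
\[
 \|\partial_y^\alpha g\|_{H^1(B')}\le C_\alpha\Bigl(\|g\|_{L^2(B)}+\sum_{|\alpha'|\le|\alpha|}\|\partial_y^{\alpha'}h_{n'}g\|_{L^2(B)}\Bigr).
\]
We use \eqref{eq.apriori}, Lemma~\ref{lem.geometry}, and induction over the construction of $\maG_{n'}$. They show that the left side is at most $C_\alpha t^\sigma e^{-\phi-\kappa_*|z|}$, with $\sigma$ independent of $\alpha$. So $u_g$ is tame. If $g'=h_{n'}g\in\maG_{n'}$, then also $\tilde Pu_g=u_{g'}+\maO(t^{-\infty})$.

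Let $\maG'$ be the space of those $g\in\maG_{n'}$ for which there is a formal series $\hat g$ with $u_g-\hat g^{<k}=t^\beta\maO(t^{-k})$ for all $k$. We claim that $g'=h_{n'}g\in\maG'$ implies $g\in\maG'$ and $P\hat g=\hat g'$.

Choose a formal solution of $PV=\hat g'$. Lemma~\ref{lem.radiation} applies to $u_g-V^{<k+1}$ for each $k\ge1$, and the resulting $c$ does not depend on $k$. Add to $V$ the homogeneous formal solution with first term $t^\beta c$. Now the second assertion of the lemma applies, and the claim follows with $\hat g=V$.

The claim shows that $\ker h_{n'}\subset\maG'$ and, for $n'<N$, that $\maG'$ is stable under $S_{n'}$. It is clearly stable under multiplication by symmetric polynomials in that case. Hence $\maG'=\maG_{n'}$. \qed

\section{Asymptotic expansions along a cascade}\label{sec.cascade}

\subsection{Matching at a corner}
Let $m\ge2$. A prime marks objects that belong to the cascade $(j_0,\dots,j_{m-1})$, whose inner variables are $(y_m,z)$. The face $q_{m-1}=0$ of $\maM$ is $\maM'\times\Omega_m$, and $J=J'$ on it. We consider double series $\sum_{i\ge0}\sum_{l\ge l_i}X_{il}$ with
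\[
 X_{il}\in t^\beta\,t_{m-1}^{-i}\,t_m^{-l}\;\CI(\maM'\times\Omega_m)[\log t_1,\dots,\log t_m]\otimes\maG_n\,.
\]
They arise in two ways. Given $U'=\sum_{i\ge0}U_i'$, we apply $g\mapsto\hat g$ to the factors in $\maG_{n'}$. This expands $e^{\kappa_m|y_m|}U'_i$ as $\sum_lX'_{il}$ for $t_m\to\infty$. Given $U=\sum_{k\ge0}U_k$, Taylor's formula in $q_{m-1}=t_m/t_{m-1}$ expands $U_k$ as $\sum_{i\ge0}X_{i,k-i}$.

\begin{lemma}\label{lem.matching}
If $P'U'=0$, there is a formal series $U=\sum_{k\ge0}U_k$ with $PU=0$ and $X=X'$. If $U'_0=A'g(\omega_1,\dots,\omega_{m-1})$, then $U_0=A\,a_m(\omega_m)g$.
\end{lemma}

\begin{proof}
We solve \eqref{eq.recursion} with $Y=0$. At step $k$ we may add
\[
 A\,c(t_1-t_m,\dots,t_{m-1}-t_m,\omega),\qquad
 c\in t_{m-1}^{-k}\,\CI(\maM'\times\Omega_m)[\log t_1,\dots,\log t_{m-1}]\otimes\ker h\,.
\]
Indeed, this function lies in $\maQ^k\otimes\ker h$ and is annihilated by $P_1$. Adding it changes $X_{k0}$ by $A't_m^{\beta_m}c$. We choose $c$ so that $\Pi(X_{k0}-X'_{k0})$, as a polynomial in $\log t_m$, has no constant term. For $k=0$ this gives the stated $U_0$.

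Let $P^\flat=e^{\kappa_m|y_m|}h_{n'}e^{-\kappa_m|y_m|}$ be the operator of Section~\ref{sec.block}. The operators $P'_l$ contain no derivatives in $(y_m,z)$. By Proposition~\ref{prop.block}, the rows $X'_i=\sum_lX'_{il}$ therefore satisfy the formal equations
\[
 P^\flat X'_i+\sum_{l=1}^iP'_lX'_{i-l}=0\,.
\]
The rows of $X$ satisfy the same equations. To see this, expand $PU=0$ in $q_{m-1}$. The Taylor series of the interaction between $B_m$ and the earlier blocks is its multipole expansion in $y_m$, so $P$ becomes $P^\flat+\sum_lP'_l$.

Suppose that $X\ne X'$, and let $i$ be the first index at which the rows differ. Then $P^\flat(X_i-X_i')=0$, with $y_1,\dots,y_{m-1}$ as parameters. By Corollary~\ref{cor.formal}, $X_{i0}-X'_{i0}$ is nonzero, takes values in $\ker h$, and does not contain $\log t_m$. This contradicts our choice of $c$.
\end{proof}

\subsection{The main theorem}
We attach a formal solution $U$ to each cascade. For $m=1$ it is $\hat\psi$, and for $m\ge2$ it is given inductively by Lemma~\ref{lem.matching}. Thus
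\[
 U_0=t^\beta J\,a_m(\omega_m)\cdots a_1(\omega_1)\psi\,.
\]

\begin{theorem}\label{thm.general}
Let $\bj$ be any cascade, $\maK\subset\maM_\bj$ compact, $0<\varepsilon<1$, and $k\ge0$. There is $C$ such that
\[
 \bigl|e^{\phi(y)}\psi(y,z)-U^{<k}(y,z)\bigr|\le C\,t^\beta t_m^{-k}(\log t_1)^C\jb z^Ce^{-\rho_n(z)}
\]
whenever $(q,\omega)\in\maK$, $t_1\ge2$, $t_m\ge t_1^\varepsilon$, and $|z_i|\le|x_{j_m}|$ for all $i$.
\end{theorem}

\begin{proof}
We use induction on $m$.

\emph{Step 1: reductions.} The set $\maM$ is stable under decreasing the $q_\mu$. So we may assume that $\maK=\{q_\mu\le\theta_\mu,\ \omega_\mu\in\maK_\mu\}$. We may also assume that $\maM$ contains a set $\maK^+$ of the same form, with $\theta^+_\mu>\theta_\mu$ and with compact neighborhoods $\maK_\mu^+$ of $\maK_\mu$. Choose smooth functions $\vartheta_\mu\ge0$ on the spheres that vanish near $\maK_\mu$ and are at least $1$ outside $\maK_\mu^+$.

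Let $x^*=(y^*,z^*)$ be a point as in the statement, and let $\lambda=t_1(y^*)$. Let $M$ be arbitrary. We write $f\lesssim g$ if $f\le C\lambda^{C_0}g$, where $C_0$ is independent of $M$ and of the parameters chosen below in terms of $M$. It suffices to show that, for arbitrarily large $k$ and some $\delta>0$,
\begin{equation}\label{eq.goal}
 |e^\phi\psi-U^{<k}|\lesssim\lambda^{-M}e^{-\rho_n}\quad\text{at }x^*,\qquad\text{if $\lambda$ is large and }|z^*|\le\lambda^\delta.
\end{equation}
Indeed, surplus terms of $U$ are bounded by \eqref{eq.quasimode}. For bounded $\lambda$, or for $|z^*|>\lambda^\delta$, the theorem follows from \eqref{eq.apriori} and Lemma~\ref{lem.geometry}(i) by enlarging $C$.

\emph{Step 2: the weight.} We use three scales
\[
 \ell_0=\lambda^{\varepsilon/2},\qquad\ell_1=\lambda^{\delta_1},\qquad\ell_2=\lambda^{\delta_2},\qquad 0<2\delta_2<\delta_1\le\varepsilon/4\,,
\]
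and we put $\delta=\delta_2/2$. Let $F(z)$ be given by Proposition~\ref{prop.weight}, and let $\Phi=\phi+F$. Let $D$ be the maximum of the functions
\begin{gather*}
 0\,,\qquad t_1-2\lambda\,,\qquad t_{\mu+1}-\theta_\mu^+t_\mu+\ell_0\quad(\mu<m)\,,\qquad t_\mu\vartheta_\mu(\omega_\mu)\quad(\mu\le m)\,,\\
 F-\ell_2\,,\qquad F-\tfrac18\kappa_*^2\,(t_m-2\ell_1)_+\,.
\end{gather*}
Then $D=0$ on the unit ball around $x^*$. We claim that, almost everywhere,
\begin{equation}\label{eq.monotone}
 |\nabla D|^2\le C\,\nabla\Phi\cdot\nabla D\,,
\end{equation}
with $C$ independent of the scales. It suffices to check this for each function in the list, on the set where it is positive. All of them have bounded gradient. The operator $\nabla\Phi\cdot\nabla=T+\nabla F\cdot\nabla_z$ maps $t_1-2\lambda$ to $1$, and the next functions to $1-\theta_\mu^+>0$. It maps $t_\mu\vartheta_\mu$ to $\vartheta_\mu$, and $|\nabla(t_\mu\vartheta_\mu)|^2\le C\vartheta_\mu$. For the last two functions we have $F>0$, so the result is at least $\kappa_*^2/8$ by Proposition~\ref{prop.weight}(ii). This proves \eqref{eq.monotone}.

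Let $G=\Phi-\eta D-s\log t_m$. By \eqref{eq.monotone}, we can fix $\eta\in(0,1)$, independently of the scales, so that for each $s>0$ and large $t_m$
\begin{equation}\label{eq.gradG}
 |\nabla G|^2\le|\nabla\Phi|^2-2\eta\nabla\Phi\cdot\nabla D-\frac{2s}{t_m}+2\eta^2|\nabla D|^2+\frac{Cs^2}{t_m^2}\le|\nabla\Phi|^2-\frac s{t_m}\,.
\end{equation}
Let $\Sigma=\{D\le2\ell_2,\ t_m\ge\ell_1\}$. On this compact set,
\[
 (q,\omega)\in\maK^+,\qquad t_1\le3\lambda\,,\qquad t_\mu\ge\ell_0/2\quad(\mu<m)\,,\qquad |z|\le C\ell_2\le\sqrt{t_m}\,.
\]

We now choose the parameters, in the following order. First take $k'\ge4M/(\varepsilon\eta)$. If $m\ge2$, let $C'$ be the constant in the induction hypothesis for $k'$, $\varepsilon/3$, and the projection of $\maK^+$, and take $\delta_1\le1/C'$. Then take any $k\ge k'+M/(\delta_1\eta)$. Finally, take $\delta_2$ so small that the powers of $\jb z$ in \eqref{eq.quasimode}, up to order $k$, are $O(\lambda)$ on $\Sigma$. For $u=\psi-e^{-\phi}U^{<k}$ we then have, on $\Sigma$,
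\begin{equation}\label{eq.onSigma}
 e^{\phi+\rho_n}|u|\lesssim1\,,\qquad e^{\phi+\rho_n}|h_Nu|\lesssim\ell_1^{-k}\le\lambda^{-M}.
\end{equation}

\emph{Step 3: the initial data.} Let $\Sigma_0=\Sigma\cap\{t_m\le\ell_1+1\}$. We claim that
\begin{equation}\label{eq.initial}
 \|e^\phi u\|_{L^2(\Sigma_0)}\lesssim\lambda^{-M/\eta}.
\end{equation}
For $m=1$ this follows from Proposition~\ref{prop.block}. For $m\ge2$, put $\tilde X=\sum_{i<k'}\sum_{l<k-i}X_{il}$ and write
\[
 e^\phi u=e^{\kappa_m|y_m|}\bigl(e^{\phi'}\psi-U'^{<k'}\bigr)+\bigl(e^{\kappa_m|y_m|}U'^{<k'}-\tilde X\bigr)+\bigl(\tilde X-U^{<k}\bigr).
\]
The first term is $\lesssim\ell_0^{-k'}\ell_1^{C'}$ by the induction hypothesis, since $\rho_{n'}(y_m,z)\ge\kappa_m|y_m|$. The second has norm $\lesssim\ell_1^{k'-k}$ by Proposition~\ref{prop.block}, since $X=X'$. The third is a Taylor remainder in $q_{m-1}$, so it is $\lesssim(\ell_1/\ell_0)^{k'}$. This proves \eqref{eq.initial}.

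On $\Sigma_0$ we have $D\ge F$, and hence $G\le(1-\eta)\Phi+\eta\phi$. H\"older's inequality, \eqref{eq.onSigma}, and \eqref{eq.initial} give
\begin{equation}\label{eq.holder}
 \|e^Gu\|_{L^2(\Sigma_0)}\le\|e^\Phi u\|_{L^2(\Sigma_0)}^{1-\eta}\,\|e^\phi u\|_{L^2(\Sigma_0)}^{\eta}\lesssim\lambda^{-M}.
\end{equation}

\emph{Step 4: propagation.} On $\Sigma$ we have $W\ge-C/t_m$. Consider functions supported in $\Sigma$ that lie in $\maH_n$ for fixed $y$. Since $n<N$, Proposition~\ref{prop.weight}(iii) gives $h_N\ge\frac12|\nabla\Phi|^2-C/t_m-\lambda^{-2}$ on such functions. By \eqref{eq.gradG}, a fixed large $s$ yields
\[
 h_N-\tfrac12|\nabla G|^2\ge t_m^{-1}-\lambda^{-2}\ge(4\lambda)^{-1}.
\]
Let $\chi$ be a Lipschitz function of $D$ and $t_m$, supported in $\Sigma$, with $0\le\chi\le1$, $|\nabla\chi|\le C$, and $\chi=1$ on $\{D\le\ell_2,\ t_m\ge\ell_1+1\}$. The function $\Xi=\chi e^G$ is symmetric in $z$, so \eqref{eq.agmon} gives
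\[
 \|\chi e^Gu\|\le C\lambda\Bigl(\|e^Gh_Nu\|_{L^2(\Sigma)}+\|e^Gu\|_{L^2(\Sigma_0)}+\|e^Gu\|_{L^2(\Sigma\cap\{D\ge\ell_2\})}\Bigr).
\]
The first two norms on the right are $\lesssim\lambda^{-M}$ by \eqref{eq.onSigma} and \eqref{eq.holder}. The third is $\lesssim e^{-\eta\ell_2}$. On the unit ball around $x^*$ we have $\chi=1$ and $G\ge\phi+\rho_n-C\log\lambda$. Now \eqref{eq.local} and \eqref{eq.onSigma} give \eqref{eq.goal}.
\end{proof}

Theorem~\ref{thm.main} is the case $n=0$, since $\phi=\rho_N$ by Lemma~\ref{lem.geometry}.

\section{The leading coefficient}\label{sec.leading}

We now prove Theorem~\ref{thm.nonzero}.

\subsection{Bosons}
Let $\varphi_n>0$ be the normalized bosonic ground state of $H_n$. The function $\log\varphi_n$ is globally Lipschitz. This follows from Harnack's inequality \cite{AS} and the estimate $|\nabla\varphi_n(x)|\le C\sup_{|x'-x|\le1}\varphi_n(x')$ \cite{HHS,FS}, both of which are uniform in $x$. Following the idea of \cite{HO,AHHM}, we average over the inner electrons to get a differential inequality.

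\begin{lemma}\label{lem.mean}
Let $n<n'$ and $f(y)=\int\varphi_n(z)^2\log\bigl(\varphi_{n'}(y,z)/\varphi_n(z)\bigr)\,dz$. Then $f$ is Lipschitz and $e^{f(y)}\asymp\varphi_{n'}(y,0)$. Let $r_{\min}$ be the smallest of the $|x_i|$ occurring in $y$. Where $r_{\min}$ is large, we have weakly
\begin{equation}\label{eq.mean}
 \tfrac12\Delta f+\tfrac12|\nabla f|^2\le E_n-E_{n'}+W_1+Cr_{\min}^{-2}\,.
\end{equation}
\end{lemma}

\begin{proof}
The first assertions hold because $\log\varphi_{n'}$ is Lipschitz. The function $g=\log(\varphi_{n'}/\varphi_n)$ is a weak solution of
\[
 \tfrac12\operatorname{div}(\varphi_n^2\nabla g)+\tfrac12\varphi_n^2|\nabla g|^2=\varphi_n^2\,(E_n-E_{n'}+W)\,.
\]
Integrate in $z$ and use $|\nabla f|^2\le\int\varphi_n^2|\nabla g|^2dz$. As $\varphi_n$ is bounded and decays exponentially, $\int\varphi_n^2W\,dz=W_1+O(r_{\min}^{-2})$.
\end{proof}

In the setting of Section~\ref{sec.block}, the lemma says that $e^f$ is a supersolution of $L=-\frac12\Delta_y+\frac12\kappa^2+W_1+Ct^{-2}$ for large $t$ and $\omega$ in a small cap around a given $\omega_0\in\Omega$. Choose a smooth $\chi$ with $\chi(\omega_0)=1$ and $\chi=-1$ on the boundary of the cap. Let $w=e^{-\phi}t^\beta(\chi+t^{-1/2})$. Then, for large $t$,
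\[
 Lw=e^{-\phi}t^\beta\bigl(-\tfrac12t^{-3/2}+O(t^{-2}\log^2t)\bigr)<0\,.
\]
Moreover, $w$ is negative over the boundary of the cap and tends to $0$ at infinity. The maximum principle gives $e^f\ge cw$. So $\varphi_{n'}(t\omega_0,z)\ge c\,t^\beta e^{-\phi}$ for $|z|\le1$. By Proposition~\ref{prop.block}, $a_\mu(\omega_0)\varphi_{n'}$ is a positive multiple of $\varphi_n$. This proves the bosonic part of Theorem~\ref{thm.nonzero}.

\subsection{Fermions}
We need a known one-body fact; see \cite{FHHH}. We include a proof by Kato's method \cite{Ka}.

\begin{lemma}\label{lem.onebody}
For $N=1$, the leading coefficient of a nonzero eigenfunction $f$ does not vanish identically.
\end{lemma}

\begin{proof}
Otherwise $\hat f=0$, and Section~\ref{sec.block} shows that $w=r^{s+1}e^{\kappa r}f$ decays rapidly, with its derivatives, for every $s$. Regard $w$ as a function of $r=|x|$ with values in $L^2(\mathbb S^2)$. Put $Q=2\kappa sr+s^2+s-2r^2v+\Delta_{\mathbb S^2}$. The equation reads $r^2w''=2r(\kappa r+s)w'-Qw$. Hence
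\[
 \frac d{dr}\bigl(r^2\|w'\|^2+\jb{w,Qw}\bigr)=\bigl(2r+4r(\kappa r+s)\bigr)\|w'\|^2+\jb{w,Q'w}\ge0
\]
for $r\ge r_0$ and all large $s$. So $\jb{w,Qw}\le0$ there. Letting $s\to\infty$ gives $f=0$ for $r\ge r_0$. By analyticity away from the nuclei, $f=0$.
\end{proof}

In both cases of Theorem~\ref{thm.nonzero}, a dilation makes the nuclei independent of the parameter and multiplies the repulsion by a small number $\gamma$. In case (i), $\gamma=1/Z$. We use the following three facts, for $n\le N$.
\begin{enumerate}[(a)]
\item As $\gamma\to0$, the ground state projection $\Pi_n(\gamma)$ converges in norm. The range of the limit $\Pi_n^0$ is irreducible under $SO(3)\times SU(2)$ in case (i), and under $SU(2)$ in case (ii).
\item There are $g\in\operatorname{Ran}\Pi_n^0$ and $\varphi\in\operatorname{Ran}\Pi_{n-1}^0$ for which $f(x)=\jb{\varphi,g(x,\cdot)}$ is not identically zero.
\item For small $\gamma>0$, the sequence $E_0,\dots,E_N$ is strictly convex.
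\end{enumerate}

In case (ii), the unperturbed ground spaces consist of Slater determinants and form a spin singlet or a spin doublet. This gives (a) and (b). The second difference $E_{n+1}-2E_n+E_{n-1}$ is positive at $\gamma=0$ if $n$ is even. If $n$ is odd, it equals $\gamma\iint|f_0(x)|^2|f_0(x')|^2|x-x'|^{-1}+O(\gamma^2)$, where $f_0$ is the singly occupied orbital. This gives (c).

In case (i), we use the explicit ground states found by Friesecke and Goddard \cite{FG}. They prove (a), and they show that $\operatorname{Ran}\Pi_n^0$ contains a vector $\Psi_n+c_n\Psi_n'$ of the following form. The vector $\Psi_n$ is the normalized Slater determinant of the first $n$ of the spin orbitals
\[
 1s{\uparrow},\ 1s{\downarrow},\ 2s{\uparrow},\ 2s{\downarrow},\ 2p_1{\uparrow},\ 2p_2{\uparrow},\ 2p_3{\uparrow},\ 2p_1{\downarrow},\ 2p_2{\downarrow},\ 2p_3{\downarrow}\,.
\]
The unit vector $\Psi_n'$ contains no $2s$ electron, $|c_n|<1$, and $c_n=0$ unless $n\in\{4,5,6\}$. The matrix element of the annihilation operator of the $n$th orbital between two consecutive vectors therefore has modulus at least $1-|c_nc_{n-1}|>0$. This is (b). For (c), the second differences at $n=1,2$ are treated as in case (ii). For $n=3,\dots,10$, the energies computed in \cite{FG} give $E_n-E_{n-1}=-\frac18+\gamma e_n+o(\gamma)$, where the rounded values of $e_n$ are
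\[
 0.40,\quad0.54,\quad0.77,\quad0.93,\quad1.09,\quad1.31,\quad1.47,\quad1.64\,.
\]
They increase strictly, and (c) follows.

Property (c) says that $I_1<\dots<I_N$. Consider now the step from $n$ to $n-1$ electrons, for which $\beta=(Z-\gamma(n-1))/\kappa-1$. Put $g_\gamma=\Pi_n(\gamma)g$ and $\varphi_\gamma=\Pi_{n-1}(\gamma)\varphi$. The following estimates are uniform for small $\gamma$.

By Kato's inequality and the positivity of the repulsion, $\|g_\gamma(x,\cdot)\|$ is a subsolution of $-\frac12\Delta+v+\frac12\kappa^2$. It is bounded by \eqref{eq.local}. Comparison with the supersolution $r^{Z/\kappa-3/4}e^{-\kappa r}$ gives $\|g_\gamma(x,\cdot)\|\le Cr^{\beta+1/2}e^{-\kappa r}$ for large $r=|x|$. In the same way, the density of $\varphi_\gamma$ is bounded and decays exponentially, so $\|(W-W_1)\varphi_\gamma\|=O(r^{-2})$. Let $w_\gamma(r)$ be a fixed spherical harmonic component of $r^{-\beta}e^{\kappa r}\jb{\varphi_\gamma,g_\gamma(x,\cdot)}$. The eigenvalue equation gives
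\[
 \tfrac12w_\gamma''-\bigl(\kappa-(\beta+1)/r\bigr)w_\gamma'=O(r^{-3/2})\,.
\]
As in \eqref{eq.ode}, $w_\gamma'=O(r^{-3/2})$. Since $w_\gamma\to w_0$ in $L^2_{\rm loc}$, it follows that $w_\gamma(\infty)\to w_0(\infty)$.

The function $f$ in (b) is a one-electron eigenfunction. By Lemma~\ref{lem.onebody}, $w_0(\infty)\ne0$ for some component. So, for small $\gamma$, the map $g\mapsto a_\mu(\cdot)g$ on $\ker h_n$ is nonzero. Its kernel is invariant under the group in (a), and $\ker h_n$ is irreducible for small $\gamma$. Hence the map is injective. This holds at every step, and therefore $a\not\equiv0$.

In case (i), the matrix elements of each $a_\mu$ span a finite-dimensional, rotation invariant space of functions on the sphere. So they are polynomials, and $a\ne0$ almost everywhere. This completes the proof of Theorem~\ref{thm.nonzero}. \qed

\section{Bounds in all directions}\label{sec.global}

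We finally prove Theorem~\ref{thm.global}. The induction on the number of distant electrons is that of \cite{HHA,AHHM}. The new ingredient is a pair of comparable barriers.

Assume $I_1<\dots<I_N$. For $m\le N$ and $y=(x_1,\dots,x_m)$, define $w_m(y)$ and $\Upsilon_m(y)$ as in Theorem~\ref{thm.global}, with the products restricted to indices at most $m$. In this section $r_j=|x_j|$, without reordering, and $r_{\min}=\min_jr_j$. As before, $\phi=\sum_j\kappa_jr_j$ and $T=\sum_j\kappa_j\partial_{r_j}$.

\subsection{The barriers}
On $\maE=\{r_{\min}>R\}$, let $s_{ij}=(|x_i-x_j|^2+R^2)^{1/2}$ and
\[
 L_\pm=-\frac12\Delta+\sum_{j\le m}\Bigl(I_j-\frac{Z-N+m}{r_j}\Bigr)+\sum_{i<j}\frac1{s_{ij}}\mp C_1\Bigl(\frac1{r_{\min}^2}+\sum_{i<j}\frac{R^2}{s_{ij}^3}\Bigr).
\]

\begin{lemma}\label{lem.barrier}
For every $C_1$ and all large $R$, there are $u_\pm\in H^1(\maE)$ with $u_\pm\asymp\Upsilon_m$ and $\pm L_\pm u_\pm\ge0$ weakly.
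\end{lemma}

\begin{proof}
Choose a smooth $\theta\ge1/4$ on $[-1,1]$ with $\theta(\tau)=1+\tau$ for $\tau\ge-1/2$. For $i<j$, put $\sigma_{ij}=s_{ij}\,\theta((r_i-r_j)/s_{ij})$. With large constants $C_2$ and $K$, let
\begin{align*}
 \Lambda&=\sum_{i<j}(R/\sigma_{ij})^{1/2}-(R/r_m)^{1/2}+C_2\,\frac{r_m}{r_{m-1}+r_m}\,,\\
 f_\pm&=\sum_j\beta_j\log r_j+\sum_{i<j}\frac1{\kappa_j-\kappa_i}\log\frac{\sigma_{ij}}{r_i+r_j}\pm K\Lambda\,.
\end{align*}
Terms containing $r_{m-1}$ are omitted if $m=1$. As $\Lambda$ is bounded, $g_\pm=e^{f_\pm-\phi}\asymp w_m$ for fixed $K$ and $R$. In the estimates below, the constants do not depend on $K$ or $R$. On $\maE$,
\begin{equation}\label{eq.second}
 |\nabla f_\pm|^2+|\Delta f_\pm|\le CK^2\Bigl(r_{\min}^{-2}+\sum s_{ij}^{-2}\Bigr).
\end{equation}

Fix a small $\delta>0$, and let $\maV\subset\maE$ be the open set where $r_i-r_j>-\delta s_{ij}$ for all $i<j$. On $\maV$ we have $r_j\le(1+5\delta)r_i$ and $\sigma_{ij}=s_{ij}+r_i-r_j$. If $\alpha$ is the angle between $x_i$ and $x_j$, then
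\[
 s_{ij}\,T\sigma_{ij}=(\kappa_i-\kappa_j)\sigma_{ij}+(\kappa_ir_j+\kappa_jr_i)(1-\cos\alpha)\,.
\]
Since $1-\cos\alpha\le2s_{ij}^2/r_i^2$, this gives $T\log\sigma_{ij}=-(\kappa_j-\kappa_i)/s_{ij}+O(1/r_i)$. Also, $T\bigl(r_m/(r_{m-1}+r_m)\bigr)\ge c/r_{m-1}$, because $\kappa_m>\kappa_{m-1}$. Put
\[
 e=r_{m-1}^{-1}+R^{1/2}\Bigl(r_m^{-3/2}+\sum s_{ij}^{-3/2}\Bigr).
\]
For a suitable $C_2$ we get $T\Lambda\ge ce$ on $\maV$. In $L_\pm g_\pm/g_\pm$, the terms proportional to $1/r_m$ and to $1/s_{ij}$ cancel. With \eqref{eq.second}, we obtain
\[
 \pm L_\pm g_\pm/g_\pm\ge(cK-C-CK^2/R)\,e>0\quad\text{on }\maV,
\]
if first $K$ and then $R$ are chosen large.

Suppose that $g_\pm(y)\ge g_\pm(\pi y)$ for all permutations $\pi$. Taking for $\pi$ the transposition of $i<j$, and using \eqref{eq.second}, we find
\[
 (\kappa_j-\kappa_i)(r_j-r_i)\le f_\pm(y)-f_\pm(\pi y)\le CKR^{-1}|x_i-x_j|\,.
\]
So $y\in\maV$ if $R$ is large. Each $g_-\circ\pi$ is thus a subsolution near the points where it is maximal, and we take $u_-=\max_\pi g_-\circ\pi$.

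For the supersolution, put $g_\pi=g_+\circ\pi$, $u_+=(\sum_\pi g_\pi^{1/2})^2$, and $\lambda_\pi=(g_\pi/u_+)^{1/2}$. A direct calculation gives
\[
 \frac{L_+u_+}{u_+}=\sum_\pi\lambda_\pi\frac{L_+g_\pi}{g_\pi}+\frac18\sum_{\pi,\pi'}\lambda_\pi\lambda_{\pi'}\,|\nabla\log g_\pi-\nabla\log g_{\pi'}|^2.
\]
At a given point, let $g_{\pi_0}$ be maximal. Then $L_+g_{\pi_0}\ge0$ and $\lambda_{\pi_0}\ge1/m!$. By \eqref{eq.second}, the first sum is at least $-CK^2R^{-1}\sum_{\pi\ne\pi_0}\lambda_\pi$. The $\kappa_j$ are distinct, so the second sum is at least $c\sum_{\pi\ne\pi_0}\lambda_\pi$. Hence $L_+u_+\ge0$ for large $R$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.global}}
We show by induction on $m$ that $\|\psi(y,\cdot)\|\le C\,\Upsilon_m(y)$ and, for the bosonic ground state, that $\psi(y,0)\ge c\,\Upsilon_m(y)$. The case $m=0$ is trivial, and the case $m=N$ is the theorem.

If $x_m$ stays in a bounded set, then $w_m(y',x_m)\asymp w_{m-1}(y')$. Suppose instead that the bounded variable is $x_i$, with $i<m$. Exchanging it with $x_m$ multiplies $w_m$ by at least $c\,e^{(\kappa_m-\kappa_i)r_m}\jb{r_m}^{-C}$, which is bounded below. Hence $\Upsilon_m(y',x_m)\asymp\Upsilon_{m-1}(y')$ for bounded $x_m$. On $\{r_{\min}\le R+1\}$, both claims now follow from the induction hypothesis. For the first we use \eqref{eq.local}, and for the second the Lipschitz continuity of $\log\psi$.

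On $\maE$ we have $W\ge W_1-Cr_{\min}^{-2}-\Theta$, where $\Theta=\sum_{i,j}\min(|z_j|,r_i)/r_i^2\le C/R$. By \eqref{eq.gap},
\[
 h_{N-m}+W\ge W_1-Cr_{\min}^{-2}\,.
\]
Kato's inequality for vector-valued functions then shows that $\|\psi(y,\cdot)\|$ is a subsolution of $L_+$, for some $C_1$ independent of $R$. The potential of $L_+$ is positive for large $R$, so the weak maximum principle gives $\|\psi(y,\cdot)\|\le Cu_+$.

For the lower bound, take $f$ from Lemma~\ref{lem.mean}, with $n'=N$ and $n=N-m$. Convolve it in each $x_i$ with a smooth radial probability density, dilated to have support of radius $R/4$. The result $\tilde f$ differs from $f$ by a bounded function. By convexity, it satisfies \eqref{eq.mean} with the right side convolved in the same way. By Newton's theorem, the convolution leaves $1/r_i$ unchanged on $\maE$, and it turns $|x_i-x_j|^{-1}$ into a function bounded by
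\[
 \min\bigl(|x_i-x_j|^{-1},C/R\bigr)\le s_{ij}^{-1}+C'R^2s_{ij}^{-3}.
\]
So $e^{\tilde f}$ is a supersolution of $L_-$, again for some $C_1$ independent of $R$. The weak maximum principle gives $\psi(y,0)\asymp e^{\tilde f}\ge cu_-$. This completes the induction. \qed

\end{document}
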